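# The Fourier transform of the Brownian web

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an Itô–Wiener expansion for all square-integrable functionals of the Brownian web. It is an explicit unitary map onto $L^2(\Pi)$, where $\Pi$ is carried by the ranges of one planar Lévy process. Conditioning on an open set $O$ becomes multiplication by $\mathbf 1\{S\subset O\}$. We then determine which planar domains split the web, diagonalize the dynamical Brownian web, show that the web has no nontrivial two-dimensional subnoise, and obtain a continuum of non-isomorphic black noises with the same spectral type.

## 1. Introduction

Write points of the plane as $z=(s,x)$, time first. The Brownian web [TW, FINR] is a family $(X^z)_{z\in\mathbb R^2}$ of coalescing standard Brownian motions, with $X^z$ started from $x$ at time $s$. The paths with $s=0$ form the Arratia flow. For an open set $O$, let $\mathcal F_O$ be generated by the paths started in $O$ and killed when their graphs leave $O$. Put $\mathcal F=\mathcal F_{\mathbb R^2}$. All $\sigma$-fields are complete and all Hilbert spaces are real.

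A *noise* is a stationary family of $\sigma$-fields indexed by intervals or rectangles. Disjoint sets have independent $\sigma$-fields, and the pieces of a finite partition generate the $\sigma$-field of the whole. Isomorphisms preserve these $\sigma$-fields and commute with translations.

For white noise, the Itô–Wiener expansion identifies functionals with functions of a finite set $S$, and conditioning on $O$ is multiplication by $\mathbf 1\{S\subset O\}$. Dorogovtsev and Riabov [DR] sought an intrinsic analogue for coalescing flows, in order to understand their noise.

### Previous results

- Orthogonal expansions were constructed for one stopped Brownian motion in [DR], and for each fixed $n$-point motion by Riabov [R]. An expansion for the whole flow is stated as an open problem in [R]. The expansion of [D] depends on auxiliary Wiener processes.
- Tsirelson proved that the noise of the web is *black* and attached to each functional a spectral measure on compact sets [T2, T3]. Blackness means that nonempty spectral sets are infinite, so no expansion over finite sets is compatible with the noise.
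- Tsirelson [T1] computed the Fourier–Walsh coefficients of the endpoint of one discrete coalescing walk. In the continuum, the spectral set in time of that functional is a Brownian zero set. Warren and Watanabe [WW] reproved this and bounded the dimension by $1/2$ for all functionals.
- Ellis and Feldheim [EF] proved that the web is a two-dimensional noise over rectangles. Which other regions can be used in such a noise is a question raised in [T2, §8a].
- Howitt and Warren [HW] constructed the $\theta$-couplings of two webs, which are the two-time laws of the dynamical Brownian web.

Percolation [SS] and the directed landscape [HP] also give black noises, and sharp estimates are known for the spectral sets of percolation crossings [GPS]. To my knowledge, no explicit spectral representation of the whole $L^2$ space was known for any of these models.

### Results

Let
$$p(t,x)=\frac{e^{-x^2/2t}}{\sqrt{2\pi t}}\mathbf 1_{t>0},\qquad q=-\partial_xp,\qquad \nu(dz)=q(z)^2\,dz .$$
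Let $Z=(T,Y)$ be the pure jump Lévy process with Lévy measure $\nu$, where $T$ is the sum of its jumps and $Y$ is symmetric. Then $T$ is a $\frac12$-stable subordinator and $Y$ is a Cauchy process.

Let $\Pi^\circ$ be the image of $da\,d\ell\,\mathbb P(dZ)$, for $a\in\mathbb R^2$ and $\ell>0$, under
$$S=a+\overline{\{Z_u:0\le u\le \ell\}}.$$
Put $\Pi=\delta_\emptyset+\Pi^\circ$. Almost every $S\ne\emptyset$ has at most one point at each time. Denote its first and last points by $a=a(S)$ and $b=b(S)$. The parameter $\ell$ is a function $L(S)$ of the set, and we put $L(\emptyset)=0$. If $C$ precedes $C'$ in time, put
$$q(C,C')=q\big(a(C')-b(C)\big),$$
with the value $1$ if either set is empty.

**Theorem A.** *There is a unique unitary map $F\mapsto\widehat F$ from $L^2(\mathcal F)$ onto $L^2(\Pi)$ with $\widehat F(\emptyset)=\mathbb EF$ and the following properties.*

*(a) For every open $O$, the transform of $\mathbb E[F\mid\mathcal F_O]$ is $\mathbf 1\{S\subset O\}\widehat F(S)$.*

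*(b) Let $O,O'$ be disjoint open sets, $F\in L^2(\mathcal F_O)$ and $G\in L^2(\mathcal F_{O'})$. Split $S\subset O\cup O'$, in time order, into maximal blocks $C_1,\dots,C_n$ lying alternately in the two sets. Then*
$$\widehat{FG}(S)=\widehat F(S\cap O)\,\widehat G(S\cap O')\,\frac{\prod_{j=1}^{n-2}q(C_j,C_{j+2})}{\prod_{j=1}^{n-1}q(C_j,C_{j+1})}.$$

*(c) (Krylov–Veretennikov formula.) For $z=(s,x)$, $t>s$, bounded Borel $f$ and $S\neq\emptyset$,*
$$\widehat{f(X^z_t)}(S)=p(a-z)\int q\big((t,y)-b\big)f(y)\,dy .$$

Thus the spectral measure of every functional $F$ is $|\widehat F|^2\,\Pi$. Properties (b) and (c) give the transform in closed form on a total family, and for other functionals it is an $L^2$ limit. The discrete formula of [T1] has one factor $q$ for each pair of consecutive points, and it suggested the definition of $\Pi$.

**Theorem B.** *For a closed set $C\subset\mathbb R^2$, one has $\mathcal F_{\mathbb R^2\setminus C}=\mathcal F$ if and only if*
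$$\iint\frac{\mu(dt\,dx)\,\mu(dt'\,dx')}{|t-t'|+|x-x'|^2}=\infty\tag{1}$$
*for every compactly supported probability measure $\mu$ on $C$. In particular, an open set $D$ satisfies $\mathcal F=\mathcal F_D\otimes\mathcal F_{\mathbb R^2\setminus\overline D}$ if and only if $\partial D$ has this property.*

Call a finite union of disjoint open axis-parallel rectangles, possibly unbounded, an *elementary set*.

**Corollary.**

1. *The spectrum is simple: the operators $\mathbb E[\,\cdot\mid\mathcal F_O]$, with $O$ elementary, generate a maximal abelian von Neumann algebra.*
2. *The constants and the conditional expectations $\mathbb E[X^{(0,0)}_1\mid\mathcal F_O]$, with $O$ open, span a dense subspace of $L^2(\mathcal F_{(0,1)\times\mathbb R})$.*
3. *For every functional, almost every nonempty spectral set has a time projection of Hausdorff dimension $1/2$ and a space projection of dimension $1$. Hence the web is not isomorphic to the two-dimensional noise of critical percolation on the triangular lattice.*

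The length $L$ replaces the order of a Wiener chaos. Let $\mathcal N$ be the operator that multiplies $\widehat F$ by $L$.

**Theorem C.**

*(i) If $(W,W')$ are $\theta$-coupled webs, then $\mathbb E[F(W)G(W')]=\langle F,e^{-\theta\mathcal N}G\rangle$ for all $F,G\in L^2(\mathcal F)$. On the complement of the constants, $\mathcal N$ has Lebesgue spectrum $[0,\infty)$ of infinite multiplicity.*

*(ii) Let $Q$ be a contraction of $L^2(\mathcal F)$ with $Q1=1$ that commutes with translations and with conditioning on elementary sets. Suppose that $Q(FG)=QF\cdot QG$ whenever $F$ depends on the web before some time and $G$ on the web after it. Then $Q=e^{-\theta\mathcal N}$ for some $\theta\in[0,\infty]$, where $\theta=\infty$ means $Q=\mathbb E$.*

*(iii) As a two-dimensional noise, the web has no nontrivial subnoise and no nontrivial automorphism. The only couplings of two webs that form a two-dimensional noise are the $\theta$-couplings, the identical coupling and the independent one.*

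For $0<w<\infty$, let $\mathbf N_w$ be the one-dimensional noise $(\mathcal F_{(s,t)\times(0,w)})_{s<t}$.

**Theorem D.** *The noises $\mathbf N_w$ are black, have the same spectral measure class, and satisfy $\mathbf N_w\otimes\mathbf N_{w'}\cong\mathbf N_{w+w'}$. They are pairwise non-isomorphic.*

So the width is a continuous analogue of the integer multiplicity of a white noise.

To prove Theorem A, we first construct the transform on functionals that observe only one path at a time. We then show that these span everything. The reason is that the spectral sets of two separated paths never share a time, because planar Brownian motion does not hit points.

## 2. Preliminaries

### The web

We use a version of the web that is jointly measurable in the starting point. Let $\mathcal F_{s,t}$ be generated by the $X^{(r,x)}_u$ with $s\le r\le u\le t$. These $\sigma$-fields are independent for non-overlapping intervals. For fixed $z=(s,x)$ and $t\ge s$, almost surely $X^z_u=X_u^{(t,X^z_t)}$ for all $u\ge t$. See [TW, HW]. A *slab* is a set $I\times\mathbb R$, with $I$ an open interval.

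Put $\kappa^O_{s,t}(x)=X^{(s,x)}_t$ if the graph of this path over $[s,t]$ lies in $O$. Otherwise put $\kappa^O_{s,t}(x)=\dagger$, an absorbing state. These variables generate $\mathcal F_O$.

If $O\cap O'=\emptyset$, then $\mathcal F_{O\cup O'}=\mathcal F_O\vee\mathcal F_{O'}$, and these two $\sigma$-fields are independent. To see the independence, build finitely many paths from independent Brownian motions, one per path. Let each cluster follow the driver of its first member not yet killed, if there is one. Live paths from different sets never meet, so the two killed systems depend on disjoint sets of drivers.

For closed subspaces $W_1,W_2$ of independent variables, $W_1\otimes W_2$ is the closed span of their products.

**Lemma 1.** *Let $W_1\subset L^2(\mathcal F_{-\infty,t})$ and $W_2\subset L^2(\mathcal F_{t,\infty})$ be closed subspaces. Let $\xi$ be a random element with $L^2(\sigma(\xi))\subset W_1$. Let $G(y)\in W_2$ be jointly measurable, with $\mathbb EG(\xi)^2<\infty$. Then $G(\xi)\in W_1\otimes W_2$.*

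*Proof.* By independence, $G\mapsto G(\xi)$ is an isometry on $L^2(\mathrm{law}(\xi);W_2)$. The claim holds for simple functions $G$, and these are dense. ∎

Apply this inductively to $f(X^z_{t_1},\dots,X^z_{t_n})$. It follows that every square-integrable functional of one path $X^{(s,x)}$ on $[s,t]$ lies in the closed span of the products
$$\prod_{j=1}^n f_j\big(X^{(t_{j-1},x_j)}_{t_j}\big),\qquad s\le t_0<\dots<t_n\le t,\quad f_j\text{ bounded}.\tag{2}$$

### The measure $\Pi$

A Gaussian integral gives
$$\int\cos(kx)\,q(t,x)^2dx=\frac{t^{-3/2}}{4\sqrt\pi}\Big(1-\frac{k^2t}2\Big)e^{-k^2t/4}.$$
Hence $\mathbb Ee^{-\lambda T_\ell+ikY_\ell}=e^{-\ell\Psi(\lambda,k)}$, where
$$\Psi(\lambda,k)=\int(1-e^{-\lambda t}\cos kx)\,d\nu=\frac{\lambda+k^2/2}{2\rho},\qquad\rho=\sqrt{\lambda+k^2/4}.\tag{3}$$

Since $T$ is strictly increasing and jumps whenever $Z$ does, each time carries at most one point of $S$. A *gap* is a pair of points of $S$ that are consecutive in time. Gaps correspond to jumps of $Z$. As $\nu(t>\varepsilon)=(2\sqrt{\pi\varepsilon})^{-1}$,
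$$L(S)=\lim_{\varepsilon\to0}2\sqrt{\pi\varepsilon}\ \#\{\text{gaps of duration}>\varepsilon\}.$$
So $L$ depends only on the time projection of $S$, and it is additive when $S$ is cut at a fixed time.

Put $U_\theta=\int_0^\infty e^{-\theta\ell}\,\mathbb P(Z_\ell\in\cdot)\,d\ell$. Under $\Pi^\circ$ the pair $(a,b)$ has the locally finite law $da\,U_0(db-a)$. In particular $\Pi$ is $\sigma$-finite.

**Lemma 2.** *Fix $t$. Almost every $S$ has no point at time $t$. Let $S_-,S_+$ be its parts before and after $t$. The image of $\Pi$ under $S\mapsto(S_-,S_+)$ is*
$$q(S_-,S_+)^2\,\Pi(dS_-)\,\Pi(dS_+),$$
*restricted to pairs lying before and after $t$ respectively.*

*Proof.* The closed range of $T$ is Lebesgue-null, so the first claim follows from Fubini's theorem. The second is trivial where one part is empty.

Otherwise exactly one jump, at some $u\in(0,\ell)$, straddles $t$. Apply the Mecke formula to the Poisson process of jumps. It replaces this jump by a variable $\gamma$, integrated against $du\,q(\gamma)^2d\gamma$. The pieces before and after it are independent copies of $Z$, of lengths $u$ and $\ell-u$. Now change variables to $\ell_-=u$, $\ell_+=\ell-u$ and $a(S_+)=b(S_-)+\gamma$. ∎

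Let $\mathcal H_I\subset L^2(\Pi)$ consist of the functions supported on $\{S\subset I\times\mathbb R\}$. Since $q(S_-,S_+)\ne0$ for $\Pi\otimes\Pi$-almost every such pair, the formula
$$(h_1\star h_2)(S)=\frac{h_1(S_-)\,h_2(S_+)}{q(S_-,S_+)}$$
defines a unitary map $\mathcal H_{(s,t)}\otimes\mathcal H_{(t,u)}\to\mathcal H_{(s,u)}$. The product $\star$ is associative, with unit $\mathbf 1_\emptyset$. It is a signed version of the random-set products of Tsirelson and Liebscher [T3, L].

Let $b_t(S)$ be the last point of $S$ before time $t$. We set $g(b_t)=0$ if there is no such point. Jump times are dense, so the points $b_t(S)$ with $t$ dyadic are dense in $S$. These maps therefore generate the Borel $\sigma$-field modulo $\Pi$.

We will use the following standard fact.

**(M)** Suppose a family of bounded real functions generates the $\sigma$-field. Then a bounded operator commuting with multiplication by all of them is a multiplication operator. In particular, a closed subspace invariant under them equals $L^2(E)$ for some measurable set $E$.

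## 3. One path at a time

For $z=(s,x)$ and a bounded Borel function $v$ vanishing at large times, put
$$M(z,v)=\int_s^\infty v(r,X^z_r)\,dX^z_r,\qquad m(z,v)(S)=p(a-z)\,v(b),\qquad m(z,v)(\emptyset)=0 .$$
Following [HW], call two Brownian motions in a common filtration *$\theta$-coupled* if, once both have started,
$$d\langle X,X'\rangle=\mathbf 1\{X=X'\}dr\quad\text{and}\quad |X-X'|-2\theta\!\int\mathbf 1\{X=X'\}dr\ \text{ is a martingale}.$$
Two paths of the same web are $0$-coupled.

**Lemma 3.** *Let $\theta\ge0$. Let $X,X'$ be $\theta$-coupled and started at $z,z'$, and let $M,M'$ denote the corresponding integrals. Then*
$$\mathbb E[M(z,v)M'(z',v')]=\int e^{-\theta L}\,m(z,v)\,m(z',v')\,d\Pi .$$

*Proof.* Assume that the later starting time is $0$. The left side is $\int vv'\,dc$, where
$$c(A)=\mathbb E\int_0^\infty\mathbf 1\{X_r=X'_r,\ (r,X_r)\in A\}\,dr.$$
The right side is $\int vv'\,d(g*U_\theta)$, where $g=p(\cdot-z)\,p(\cdot-z')$. We compare the transforms $\tilde c=\int e^{-\lambda t+iky}\,c(dt\,dy)$ for $\lambda>0$.

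Put $D=X-X'$ and $B=(X+X')/2$. Then
$$d\langle D\rangle=2\cdot\mathbf 1_{D\ne0}\,dr,\qquad d\langle B\rangle=\tfrac12(1+\mathbf 1_{D=0})\,dr,\qquad\langle B,D\rangle=0.$$
By the Itô and Tanaka formulas, $\Phi_r=\exp(-\lambda r+ikB_r-\rho|D_r|)$ has drift
$$-(\lambda+k^2/2+2\theta\rho)\,\mathbf 1_{D_r=0}\,\Phi_r\,dr .$$
As $|\Phi_r|\le e^{-\lambda r}$, we may take expectations. By (3), this gives $\tilde c=\mathbb E\Phi_0/\big(2\rho(\Psi+\theta)\big)$.

On the other hand,
$$p(t,y-x)\,p(t,y-x')=p(2t,x-x')\,p\big(\tfrac t2,y-\tfrac{x+x'}2\big),\qquad\int_0^\infty e^{-\rho^2t}p(2t,d)\,dt=\frac{e^{-\rho|d|}}{2\rho}.$$
Averaging over the positions at time $0$ gives $\tilde g=\mathbb E\Phi_0/(2\rho)$. Since $\tilde U_\theta=1/(\Psi+\theta)$, we get $c=g*U_\theta$. ∎

Taking $\theta=0$ and $z=z'$ shows that $M(z,v)$ and $m(z,v)$ extend by continuity to all $v\in L^2(p(\cdot-z))$. For bounded $f$, Itô's formula gives
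$$f(X^z_t)=\mathbb Ef(X^z_t)+M(z,v_f),\qquad v_f=\int q\big((t,y)-\cdot\,\big)f(y)\,dy .\tag{4}$$

For $I=(s,t)$, possibly unbounded, let $\mathcal A_I$ be the closed span of $1$ and of the $M(z,v)$ with $z\in[s,t)\times\mathbb R$ and $v$ vanishing outside $I\times\mathbb R$. Let $V_I$ be the closed span of the spaces $\mathcal A_{I_1}\otimes\dots\otimes\mathcal A_{I_n}$, over all finite partitions of $I$ into intervals. Put $V=V_{\mathbb R}$.

**Proposition 4.** *There is a unitary map $F\mapsto\widehat F$ from $V$ onto $L^2(\Pi)$ with $\widehat 1=\mathbf 1_\emptyset$ and $\widehat{M(z,v)}=m(z,v)$. It maps $V_I$ onto $\mathcal H_I$, and*
$$\widehat{FG}=\widehat F\star\widehat G\qquad\text{for }F\in V_{(s,t)},\ G\in V_{(t,u)}.\tag{5}$$

*Proof.* By Lemma 3, the rules $1\mapsto\mathbf 1_\emptyset$ and $M\mapsto m$ define an isometry $\mathcal A_I\to\mathcal H_I$. Taking $\star$-products gives an isometry on $\mathcal A_{I_1}\otimes\dots\otimes\mathcal A_{I_n}$ for each partition.

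*Consistency.* We show that $\mathcal A_{(s,u)}\subset\mathcal A_{(s,t)}\otimes\mathcal A_{(t,u)}$ and that the two isometries agree. By linearity and density, the only case to check is $M(z,v)$ with $z$ before time $t$ and with $v$ bounded and supported in a bounded time interval after $t$.

In that case $M(z,v)=G(X^z_t)$, where $G(y)=M((t,y),v)$ is a bounded $\mathcal A_{(t,u)}$-valued function. Apply (4) to its coordinates in an orthonormal basis. This shows that $M(z,v)$ lies in the tensor product. Its image in $\mathcal H_{(s,t)}\otimes\mathcal H_{(t,u)}$ vanishes if $S_+=\emptyset$. For $S_+\neq\emptyset$, write $a_\pm=a(S_\pm)$ and $b_\pm=b(S_\pm)$. If $S_-=\emptyset$, the image equals
$$\int p((t,y)-z)\,p(a_+-(t,y))\,dy\ v(b_+)=p(a_+-z)\,v(b_+).$$
If $S_-\ne\emptyset$, it equals
$$p(a_--z)\int q((t,y)-b_-)\,p(a_+-(t,y))\,dy\ v(b_+)=p(a_--z)\,q(a_+-b_-)\,v(b_+).$$
Dividing by $q(S_-,S_+)$ gives $m(z,v)$ in both cases. So the isometries combine into one isometry on $V$, and (5) holds.

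*Surjectivity.* For $u\in C_c^\infty(I\times\mathbb R)$ we have $u(a)=\int p(a-z)(\partial_s-\frac12\partial_x^2)u(z)\,dz$. Hence the image of $\mathcal A_I$ contains $u(a)v(b)$ for all $u,v\in C_c^\infty(I\times\mathbb R)$. It therefore consists of all functions in $\mathcal H_I$ that depend only on $(a,b)$.

Consequently the image of $\mathcal A_{I_1}\otimes\dots\otimes\mathcal A_{I_n}$ consists of all functions in $\mathcal H_I$ that depend only on the first and last points of $S$ in each slab. Here we use that the denominators $q$ are functions of these points. Along dyadic partitions, the $\sigma$-fields generated by these points increase to the whole $\sigma$-field, and $\Pi$ is $\sigma$-finite on each. So the images have dense union. ∎

## 4. One path at a time is enough

An *$O$-monomial* in $I$ is a product $\xi_1\cdots\xi_n$, where $t_0<\dots<t_n$ lie in $\overline I$ and each $\xi_j$ is a square-integrable functional of a single killed path $(\kappa^O_{t_{j-1},r}(x_j))_{t_{j-1}\le r\le t_j}$. Let $V_I(O)$ be the closed span of the $O$-monomials in $I$, and put $V(O)=V_{\mathbb R}(O)$.

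These spaces increase with $O$. By (2) and (4), $V_I(\mathbb R^2)=V_I$, and the products (2) are total in this space. Lemma 1 gives
$$V_{(s,u)}(O)=V_{(s,t)}(O)\otimes V_{(t,u)}(O).\tag{6}$$

**Lemma 5.** *Let $I$ be bounded and let $O,O'$ be disjoint open sets. If $F\in V_I(O)$ and $G\in V_I(O')$, then $FG\in V_I(O\cup O')$.*

*Proof.* Cut $I$ into $n$ equal intervals. In (6), split each tensor factor into constants and centred variables. This gives an orthogonal decomposition $F=\sum_\alpha F_\alpha$ over $\alpha\subset\{1,\dots,n\}$, where $\alpha$ lists the centred factors. By (5), $\widehat{F_\alpha}$ is the restriction of $\widehat F$ to the sets that meet exactly the slabs in $\alpha$. Write $G=\sum_\beta G_\beta$ in the same way.

Since $\mathcal F_O$ and $\mathcal F_{O'}$ are independent, the products $F_\alpha G_\beta$ are orthogonal, with norms $\|F_\alpha\|\|G_\beta\|$. If $\alpha\cap\beta=\emptyset$, then $F_\alpha G_\beta\in V_I(O\cup O')$. So the squared distance from $FG$ to this space is at most
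$$\iint\mathbf 1\{S\text{ and }S'\text{ meet a common slab}\}\,|\widehat F(S)|^2|\widehat G(S')|^2\,\Pi(dS)\Pi(dS').$$

By compactness, the indicator tends to $0$ as $n\to\infty$ unless the time projections of $S$ and $S'$ intersect. The closed range of $T$ has the law of the Brownian zero set. So these projections are initial pieces of the zero sets of two independent Brownian motions, which almost everywhere start at different times. They are disjoint, because planar Brownian motion does not hit the origin. Dominated convergence finishes the proof. ∎

**Proposition 6.** *$V(O)=L^2(\mathcal F_O)$ for every open $O$. In particular $V=L^2(\mathcal F)$.*

*Proof.* It suffices to prove that
$$F=f\big(\kappa^O_{s,t}(x_1),\dots,\kappa^O_{s,t}(x_n)\big)\in V_{(s,t)}(O)\tag{7}$$
for all $s<t$, all $x_j$ and all bounded Borel $f$. Indeed, a bounded function of finitely many variables $\kappa^O_{s_i,t_i}(x_i)$ is then handled by cutting at all the times $s_i,t_i$ and applying Lemma 1 repeatedly.

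We prove (7) by induction on $n$. The case $n=1$ holds by definition. For the inductive step we may assume that the $x_j$ are distinct real numbers.

Fix $\delta>0$ and a grid $s=t_0<\dots<t_N=t$. For $y\in(\mathbb R\cup\{\dagger\})^n$ put $G_N(y)=f(y)$. For $k<N$ define $G_k(y)$ by the first of the following rules that applies, with $\kappa$ acting coordinatewise.

1. If some $y_j=\dagger$, put $G_k(y)=f(\kappa^O_{t_k,t}(y))$.
2. If $|y_i-y_j|\le\delta$ for some $i<j$, take the first such pair and obtain $\tilde y$ by replacing $y_j$ with $y_i$. Put $G_k(y)=f(\kappa^O_{t_k,t}(\tilde y))$.
3. Otherwise the sets $O_j=O\cap\{(r,x):|x-y_j|<\delta/2\}$ are disjoint. Put
$$G_k(y)=G_{k+1}\big(\kappa^{O_1}_{t_k,t_{k+1}}(y_1),\dots,\kappa^{O_n}_{t_k,t_{k+1}}(y_n)\big).$$

We claim that $G_k(y)\in V_{(t_k,t)}(O)$. Under rules 1 and 2 this is the hypothesis for $n-1$ paths. Under rule 3, Lemma 5 puts every product $\prod_jf_j(\kappa^{O_j}_{t_k,t_{k+1}}(y_j))$ in $V_{(t_k,t_{k+1})}(O)$. The same then holds for every square-integrable function of this vector. Lemma 1 and backward induction on $k$ prove the claim.

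Let $X^j=X^{(s,x_j)}$ and take $\delta_m\to0$. Choose grids so fine that, with probability at least $1-2^{-m}$, every $X^j$ oscillates by less than $\delta_m/2$ on every step. Almost surely this holds for all large $m$. The recursion for $G_0(x)$ then follows the true killed paths until it stops. If it stops by rule 1 or at time $t$, then $G_0(x)=F$.

Suppose that for infinitely many $m$ it stops by rule 2, at a time $\tau_m$. Let $\sigma$ be the first meeting time of two of the $X^j$. Since $\delta_m\to0$, we have $\liminf\tau_m\ge\sigma$, so almost surely $\sigma<t$. At the last grid time not exceeding $\sigma$, the meeting paths are within $\delta_m$ of each other. Thus $\tau_m\le\sigma$, and $\tau_m\to\sigma$.

Almost surely only one pair meets at time $\sigma$, so for large $m$ rule 2 selects that pair. Its two paths agree after $\sigma$. If their meeting point lies in $O$, both survive on $[\tau_m,\sigma]$ for large $m$. If it does not, both are killed. In either case replacing one by the other changes nothing, so again $G_0(x)=F$.

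Hence $G_0(x)\to F$ almost surely and boundedly, which proves (7). ∎

## 5. Proof of Theorem A

Propositions 4 and 6 give the unitary map, and (4) gives (c). Uniqueness holds because the stated properties determine the transforms of the products (2). It remains to prove (a) and (b).

**Lemma 7.** *Let $X=X^z$, let $H$ be predictable with $\mathbb E\int H^2dr<\infty$, and let $g$ be bounded and Borel. The transform of $\int H_r\,g(r,X_r)\,dX_r$ is $g(b)$ times the transform of $\int H_r\,dX_r$.*

*Proof.* By linearity and continuity, take $H=\xi\mathbf 1_{(t,u]}$ with $\xi$ bounded and $\mathcal F_{-\infty,t}$-measurable. The first integral is $\xi\,M((t,X_t),g\mathbf 1_{(t,u]\times\mathbb R})$. Transforming the tensor factor after time $t$ gives $0$ at $S_+=\emptyset$, and otherwise
$$\xi\;p\big(a(S_+)-(t,X_t)\big)\,\big(g\mathbf 1_{(t,u]\times\mathbb R}\big)(b(S_+)).$$
The claim follows because $b(S)=b(S_+)$ when $S_+\ne\emptyset$. ∎

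**Proof of (a).** Let $\mathcal M(O)$ be the image of $L^2(\mathcal F_O)$. We must show that $\mathcal M(O)=L^2(\{S\subset O\})$.

*Step 1: $\mathcal M(O)=L^2(E_O)$ for some $E_O\subset\{S\subset O\}$.*

We first show that $\mathcal M(O)$ is invariant under multiplication by $g(b_t)$. This operator acts only on the tensor factor before $t$. By (6) and Proposition 6, it suffices to consider a product $\xi\zeta$, where $\xi\in V_{(-\infty,s)}(O)$ and $\zeta$ is a centred functional of one killed path $X$ on $[s,u]$, with $u\le t$.

Let $\tau$ be the exit time of that path from $O$. By Itô's representation theorem, $\zeta=\int_s^{u\wedge\tau}H\,dX$, with $H$ predictable for the filtration of $X$. The variable
$$\zeta_g=\int_s^{u\wedge\tau}H_r\,g(r,X_r)\,dX_r$$
is again a functional of the killed path. Lemma 7 and (5) give $g(b_t)\,\widehat{\xi\zeta}=\widehat{\xi\zeta_g}$. This proves the invariance, so (M) gives $\mathcal M(O)=L^2(E_O)$.

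For $g=\mathbf 1_{O^c}$ we have $\zeta_g=0$. So for almost every $S\in E_O$, all the points $b_t(S)$ with $t$ dyadic lie in $O$, and hence $S\subset\overline O$. Now choose open sets $O_n\uparrow O$ with $\overline{O_n}\subset O$. Since $\mathcal F_O=\bigvee_n\mathcal F_{O_n}$, we get $E_O\subset\{S\subset O\}$.

*Step 2: the reverse inclusion.*

Let $K\subset O$ be compact and put $O'=K^c$. Choose $\delta>0$ such that every open axis-parallel square of side $2\delta$ lies in $O$ or in $O'$. Consider products over consecutive time intervals in which each factor belongs to $V(O)$ or to $V(O')$.

These products are total in $L^2(\mathcal F)$. Indeed, $f(X^z_t)$ is the limit, along finer grids, of
$$f(X^z_t)\,\mathbf 1\{\text{during each step, }X^z\text{ stays at distance}<\delta\text{ from where it began that step}\}.$$
By Lemma 1 and backward induction, this variable lies in the closed span of such products over the same time interval. Totality follows from that of (2).

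Expand these products so that every nonconstant factor is centred. If all factors lie in $V(O)$, the transform vanishes outside $E_O$. If some centred factor lies in $V(O')$, then Step 1 and (5) show that the transform vanishes unless $S$ has a point in $O'$. So a total family in $L^2(\Pi)$ vanishes on $\{S\subset K\}\setminus E_O$, and this set is null. Exhausting $O$ by compact sets proves (a).

**Proof of (b).** For almost every $S\subset O\cup O'$, the sets $S\cap O$ and $S\cap O'$ are compact and have disjoint time projections. So there are finitely many blocks, and for some dyadic partition no slab meets both sets. Fix a partition and consider only such $S$.

By Lemma 2, the map $S\mapsto(S\cap O,S\cap O')$ pulls $\Pi\otimes\Pi$-null sets back to null sets. By (6), bilinearity and passage to almost everywhere convergent subsequences, we may therefore take $F=\prod F_j$ and $G=\prod G_j$, with one factor for each slab.

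We have $\mathbb E[F_jG_j\mid\mathcal F_O]=F_j\,\mathbb EG_j$. So (a) gives $\widehat{F_jG_j}=\widehat{F_j}\cdot\widehat{G_j}(\emptyset)$ on subsets of $O$, and the symmetric identity on subsets of $O'$. Now apply (5) to $FG$, to $F$ and to $G$. The factors $q$ for gaps inside a block cancel, and those that remain are the ones in (b). ∎

## 6. Proof of Theorem B and the Corollary

By Theorem A(a), $\mathcal F_{\mathbb R^2\setminus C}=\mathcal F$ if and only if $\Pi(S\cap C\ne\emptyset)=0$. Since $C$ is closed and $Z$ is quasi-left-continuous, this says that for almost every $a$ the process $a+Z$ almost surely avoids $C$.

We use the energy criterion for Lévy processes ([H]; also the one-parameter case of [KX, Theorem 1.1]). Let a Lévy process have characteristic exponent $\psi$. It hits $C$ with positive probability, from a set of starting points of positive measure, if and only if $C$ carries a compactly supported probability measure $\mu$ with
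$$\int\Big|\int e^{i\xi\cdot z}\mu(dz)\Big|^2\,\mathrm{Re}\frac1{1+\psi(\xi)}\,d\xi<\infty.\tag{8}$$

Here $\psi(\tau,k)=\Psi(-i\tau,k)$. By (3), $|\psi|\asymp(|\tau|+k^2)^{1/2}$. The arguments $\alpha$ of $k^2/2+i|\tau|$ and $\beta$ of $k^2/4+i|\tau|$ satisfy $0\le\alpha\le\beta\le\pi/2$. Hence $|\arg\psi|=|\alpha-\beta/2|\le\pi/4$, and
$$\mathrm{Re}\frac1{1+\psi}\asymp R^{-1/2},\qquad R=\max(1,|\tau|,k^2).$$

The kernel
$$K(t,x)=\int_1^\infty e^{-u(|t|+x^2)}du=\frac{e^{-|t|-x^2}}{|t|+x^2}$$
has Fourier transform
$$2\sqrt\pi\int_1^\infty\frac{u^{1/2}}{u^2+\tau^2}\,e^{-k^2/4u}\,du\asymp R^{-1/2}.$$
For the lower bound, integrate over $u\ge R$. For the upper bound, dropping the exponential, the term $\tau^2$, or both gives $O(|\tau|^{-1/2})$, $O(|k|^{-1})$ and $O(1)$ respectively.

Apply Fourier inversion for each $u$ and then Tonelli's theorem. This shows that (8) is equivalent to $\iint K(z-z')\,\mu(dz)\mu(dz')<\infty$. For compactly supported $\mu$, that is finiteness of the integral in (1). The statement about $D$ follows from $\mathcal F_D\vee\mathcal F_{\mathbb R^2\setminus\overline D}=\mathcal F_{\mathbb R^2\setminus\partial D}$. ∎

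For example, (1) holds for closed sets of locally finite length and for graphs of $\frac12$-Hölder functions of time. The case of lines recovers the factorization theorem of [EF].

**Proof of the Corollary.** The events $\{S\subset O\}$, with $O$ open, form a $\pi$-system that generates the Borel $\sigma$-field. Almost every $S$ avoids all axis-parallel lines with rational coordinate, so elementary sets suffice to generate it. Theorem A(a) and (M) now give the first statement.

The transform of $X^{(0,0)}_1$ is $p(a)\,\mathbf 1\{\emptyset\ne S\subset(0,1)\times\mathbb R\}$. It is positive on every nonempty set in this slab. Its products with the indicators $\mathbf 1\{S\subset O\}$, together with $\mathbf 1_\emptyset$, are therefore total in $\mathcal H_{(0,1)}$. This is the second statement.

The dimensions in the third statement are those of the ranges of stable processes of indices $1/2$ and $1$ [BG]. An isomorphism of two-dimensional noises preserves the spectral measures in each coordinate direction. The percolation noise is rotation invariant, so its two directions have the same spectral dimensions. ∎

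## 7. Proof of Theorem C

**(i)** In a pair of $\theta$-coupled webs, any path of $W$ and any path of $W'$ are $\theta$-coupled. The joint $\sigma$-fields of non-overlapping time intervals are independent [HW, §3].

Lemma 3 gives the formula for $F,G\in\mathcal A_I$. Independence and the additivity of $L$ extend it to $\mathcal A_{I_1}\otimes\dots\otimes\mathcal A_{I_n}$, and density extends it to $L^2(\mathcal F)$. The spectral statement holds because $L^2(\Pi^\circ)$ is a direct integral of infinite-dimensional spaces with respect to $d\ell$.

**(ii)** By the Corollary, $Q$ multiplies $\widehat F$ by a function $\chi$ with $|\chi|\le1$. The transform intertwines translations, so $\chi$ is translation invariant. We may thus write $\chi=\chi_\ell(\eta)$, where $\eta$ is the Poisson process of jumps of $Z$ on $[0,\ell]$, with intensity $du\,\nu(d\gamma)$.

By (5), multiplicativity means that $\chi(S)=\chi(S_-)\chi(S_+)$ almost everywhere, for each rational cut. Every gap contains a rational time. The Mecke formula therefore gives, for almost every $(\ell,u,\gamma,\eta)$,
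$$\chi_\ell(\eta+\delta_{(u,\gamma)})=\chi_u(\eta')\,\chi_{\ell-u}(\eta''),\tag{9}$$
where $\eta'$ is the part of $\eta$ before $u$ and $\eta''$ is the shifted part after $u$. The right side does not depend on $\gamma$.

Put $D_x\chi_\ell(\eta)=\chi_\ell(\eta+\delta_x)-\chi_\ell(\eta)$. The Poisson Fock space identity [LP, Theorem 1.1] states that
$$\mathrm{Var}\,\chi_\ell=\sum_{n\ge1}\frac1{n!}\int\big(\mathbb ED_{x_1}\cdots D_{x_n}\chi_\ell\big)^2\prod_{j=1}^n du_j\,\nu(d\gamma_j),\qquad x_j=(u_j,\gamma_j).$$
By the Mecke formula, (9) remains true almost everywhere after further points are added to $\eta$. So each integrand does not depend on $\gamma_1$. The variance is finite and $\nu$ has infinite mass, so each integrand vanishes.

Thus $\chi_\ell$ is a constant $c(\ell)$, and (9) becomes $c(u+v)=c(u)c(v)$ almost everywhere. The bounded measurable solutions are $c(\ell)=e^{-\theta\ell}$ with $\theta\in[0,\infty]$.

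**(iii)** Take for $Q$ the conditional expectation onto the subnoise, composition with the automorphism, or the map $F\mapsto\mathbb E[F(W')\mid W]$. Each is a contraction that commutes with translations. Over any finite partition of the plane into rectangles, each is a tensor product of operators that fix constants and preserve means. So (ii) applies.

A projection must have $\theta\in\{0,\infty\}$, and a unitary must have $\theta=0$. A coupling is determined by its operator $Q$, so (i) identifies it. ∎

## 8. Proof of Theorem D

The spectral measure class of $\mathbf N_w$ is the time projection of $\Pi$ restricted to $\{S\subset\mathbb R\times(0,w)\}$. Its nonempty sets are infinite, so $\mathbf N_w$ is black.

Given $T$, the jumps of $Y$ are independent. A jump of duration $t$ has size $\sqrt t\,\xi$, where $\xi$ has density
$$\varrho(\xi)=\tfrac2{\sqrt\pi}\,\xi^2e^{-\xi^2}.$$
Finitely many jumps can be made small with positive probability, and Kolmogorov's inequality controls the rest. So, given $T$, the process $Y$ stays in any given neighbourhood of $0$ up to time $\ell$ with positive probability. Hence the measure class does not depend on $w$. The tensor product rule holds because almost every $S$ avoids a given line.

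Now let $J=(0,w)$ and $J'=(0,w')$ with $w<w'$, and suppose that $\mathbf N_w\cong\mathbf N_{w'}$. The isomorphism gives a unitary map
$$\Theta:L^2(\{S\subset\mathbb R\times J\})\to L^2(\{S\subset\mathbb R\times J'\}).$$
It fixes $\mathbf 1_\emptyset$, commutes with time shifts, and is a tensor product over every partition of time.

Write $S_I=S\cap(I\times\mathbb R)$. Multiplication by $\mathbf 1\{S_I=\emptyset\}$ is the projection onto $\mathbf 1_\emptyset$ in one tensor factor, so $\Theta$ intertwines it. Hence $\Theta$ intertwines multiplication by every bounded function of the time projection.

*Step 1: $\Theta$ carries multiplication operators to multiplication operators.*

For continuous $g:\mathbb R^2\to[0,1]$ put $L_g(S)=\int_0^{L(S)}g(a+Z_u)\,du$. This is a function of $S$, since $u$ is the length $L$ of the part of $S$ preceding $a+Z_u$. The functions $L_g$ determine $S$, and so they generate the $\sigma$-field.

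Work on the invariant subspace $\{L\le c\}$, where the following operators are bounded, and put $A=\Theta L_g\Theta^{-1}$. For any partition of time, $L_g(S)=\sum_IL_g(S_I)$. So $A=\sum_IA_I$, where $A_I$ acts only on the tensor factor of $I$, commutes with functions of the time projection, and satisfies $\|A_If\|\le\|L(S_I)f\|$.

Let $t$ be a point of the partition and let $|h|\le1$. Let $e_I$ be the indicator that $I$ is the last slab before $t$ met by $S$. Then $h(b_t)=\sum_Ie_I\,h(b(S_I))$. The operator $A_I$ commutes with every term of this sum except possibly the one indexed by $I$. The $e_I$ have disjoint supports, so
$$\big\|[A,h(b_t)]f\big\|\le2\,\Big\|\sum_Ie_I\,L(S_I)\,f\Big\| .$$
The right side tends to $0$ as the partition is refined, by dominated convergence and the continuity of the inverse of $T$. By (M), $A$ is a multiplication operator.

The same argument applies to $\Theta^{-1}$, so $\Theta$ conjugates one multiplication algebra onto the other. By von Neumann's point realization theorem, this conjugation comes from a bijection $\Lambda$, defined modulo null sets, between the two spaces of sets. It preserves the measure class and the time projection, and it commutes with time shifts. Since $\Theta$ is a tensor product, $(\Lambda S)_I=\Lambda(S_I)$ almost everywhere.

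*Step 2: $\Lambda$ acts pointwise on the endpoints of gaps.*

The first point of $\Lambda S$ is unchanged if $S$ is replaced by any nonempty initial piece cut at a rational time. It is therefore a function of $a$ and of the germ of $Z$ at $0$. By Blumenthal's zero–one law it is a function of $a$ alone. By time invariance, this function has the form $(t,y)\mapsto(t,\psi(y))$.

Time reversal of $Z$ gives a map $(t,y)\mapsto(t,\varphi(y))$ for last points in the same way. Applying the argument to $\Lambda^{-1}$ shows that $\varphi,\psi:J\to J'$ are bijections modulo null sets, and that they preserve the Lebesgue measure class. Thus, for almost every $S$, each gap from $(t,y)$ to $(t',y')$ becomes a gap of $\Lambda S$ from $(t,\varphi(y))$ to $(t',\psi(y'))$.

*Step 3: $\psi$ cannot expand Lebesgue measure.*

Since $w'>w$, there are $c>1$ and a compact set $E\subset J$ of positive measure such that $|\psi(E_0)|\ge c|E_0|$ for all Borel $E_0\subset E$. Choose an interval $B$ with
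$$\varrho(B):=\int_B\varrho\ >\ r_0:=\frac{|B|\max\varrho}{c}.$$
Extend $\varphi$ and $\psi$ arbitrarily outside $J$. For every $y$ and $t$, the set $E\cap\psi^{-1}(\varphi(y)+\sqrt tB)$ has measure at most $\sqrt t|B|/c$. So at each density point $y$ of $E$,
$$\limsup_{t\to0}\ \mathbb P\Big(\frac{\psi(y+\sqrt t\,\xi)-\varphi(y)}{\sqrt t}\in B\Big)\le r_0.\tag{10}$$

Let $y_u$ be the space coordinate of $a+Z_u$. For a Borel set $\Gamma$, count the jumps $u\le\ell$ of duration greater than $\varepsilon$ with $(y_{u-},\Delta Z_u)\in\Gamma$. This count differs from its compensator
$$\int_0^\ell\nu\{\gamma=(t,x):t>\varepsilon,\ (y_u,\gamma)\in\Gamma\}\,du$$
by a centred variable of variance at most $\ell\,\nu(t>\varepsilon)$. Along $\varepsilon=n^{-4}$, the difference is almost surely $o(\nu(t>\varepsilon))$, by Borel–Cantelli.

Consider the sets $S\subset\mathbb R\times J$ with $\int_0^\ell\mathbf 1_E(y_u)\,du>0$. They have positive measure. Take the gaps of such an $S$ that have duration greater than $\varepsilon$ and start in $E$. Their number is of order $\nu(t>\varepsilon)$. Let $P_\varepsilon$ be the proportion of them whose image gap has spatial increment in $\sqrt t\,B$, where $t$ is the duration. The law of large numbers just stated and (10) give $\limsup P_\varepsilon\le r_0$ along $\varepsilon=n^{-4}$.

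The image gaps are exactly the gaps of $\Lambda S$ that have duration greater than $\varepsilon$ and start in $\varphi(E)$. Since $\Lambda$ preserves null sets, the same law of large numbers applies to $\Lambda S$. It gives $P_\varepsilon\to\varrho(B)>r_0$, a contradiction. ∎

## References

[BG] R. M. Blumenthal, R. K. Getoor, Some theorems on stable processes, *Trans. Amer. Math. Soc.* 95 (1960).

[D] A. A. Dorogovtsev, Krylov–Veretennikov expansion for coalescing stochastic flows, *Commun. Stoch. Anal.* 6 (2012).

[DR] A. A. Dorogovtsev, G. V. Riabov, Transformations of Wiener measure and orthogonal expansions, arXiv:1310.4722.

[EF] T. Ellis, O. N. Feldheim, The Brownian web is a two-dimensional black noise, *Ann. Inst. H. Poincaré Probab. Statist.* 52 (2016).

[FINR] L. R. G. Fontes, M. Isopi, C. M. Newman, K. Ravishankar, The Brownian web: characterization and convergence, *Ann. Probab.* 32 (2004).

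[GPS] C. Garban, G. Pete, O. Schramm, The Fourier spectrum of critical percolation, *Acta Math.* 205 (2010).

[H] J. Hawkes, Potential theory of Lévy processes, *Proc. London Math. Soc.* 38 (1979).

[HP] Z. Himwich, S. Parekh, The directed landscape is a black noise, arXiv:2404.16801.

[HW] C. Howitt, J. Warren, Dynamics for the Brownian web and the erosion flow, *Stochastic Process. Appl.* 119 (2009).

[KX] D. Khoshnevisan, Y. Xiao, Harmonic analysis of additive Lévy processes, *Probab. Theory Related Fields* 145 (2009).

[L] V. Liebscher, Random sets and invariants for (type II) continuous tensor product systems of Hilbert spaces, arXiv:math/0306365.

[LP] G. Last, M. D. Penrose, Poisson process Fock space representation, chaos expansion and covariance inequalities, *Probab. Theory Related Fields* 150 (2011).

[R] G. V. Riabov, Itô–Wiener expansion for functionals of the Arratia's flow $n$-point motion, arXiv:1507.00472.

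[SS] O. Schramm, S. Smirnov, On the scaling limits of planar percolation, *Ann. Probab.* 39 (2011).

[T1] B. Tsirelson, Fourier–Walsh coefficients for a coalescing flow (discrete time), arXiv:math/9903068.

[T2] B. Tsirelson, Scaling limit, noise, stability, arXiv:math/0301237.

[T3] B. Tsirelson, Nonclassical stochastic flows and continuous products, *Probab. Surveys* 1 (2004).

[TW] B. Tóth, W. Werner, The true self-repelling motion, *Probab. Theory Related Fields* 111 (1998).

[WW] J. Warren, S. Watanabe, On spectra of noises associated with Harris flows, arXiv:math/0307287.
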